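\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Fit}{\mathrm{Fit}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

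\begin{document}

\title[The structure of invariant subalgebras]{The structure of invariant subalgebras of group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the von Neumann subalgebras of $L(G)$ invariant under conjugation by $G$, for an arbitrary countable group $G$. Each of them is built from an invariant random subgroup, twisted by a projective representation with values in the algebra of the local FC-centre of that subgroup. If $G$ is torsion-free, or merely has torsion-free amenable radical, this is a classification by commutative data. In particular, if $E$ is the conditional expectation onto an invariant subalgebra, the operators $g^{-1}E(g)$ then commute with each other and are supported on the Fitting subgroup. For such groups we also list all invariant subfactors. Each is isomorphic to $L(N/Z(N))$ for a normal subgroup $N$.
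\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ acts on its von Neumann algebra $L(G)$ by conjugation, and a von Neumann subalgebra preserved by this action is called \emph{invariant}. Such subalgebras are the operator algebraic counterpart of normal subgroups. Invariant subfactors were studied by Alekseev and Brugger \cite{AB} and by Chifan and Das \cite{CD}. Kalantar and Panagopoulos \cite{KP} then showed that, for a large class of higher rank lattices, every invariant subalgebra is $L(N)$ for a normal subgroup $N$. This conclusion was named the \emph{ISR property} in \cite{AJ}. It holds for ICC acylindrically hyperbolic groups \cite{CDS}, for a number of amenable groups \cite{JZ,DJ,ADJS} and for mixed identity-free groups \cite{AKP,AGHJ}.

Many familiar groups do not have the ISR property. If $A$ is an abelian normal subgroup, every measurable factor of the algebraic action $G\curvearrowright\widehat A$ gives an invariant subalgebra, and there may be others. Amrutam, Dudko, Jiang and Skalski \cite{ADJS} found that $GL(\infty,F_2)\ltimes F_2^\infty$ has exactly one invariant subalgebra not coming from a normal subgroup, and that it is non-abelian. They also analysed the lamplighter group. Further semidirect products are treated in \cite{JLiu,JLi}, and groups with a prescribed number of such subalgebras are constructed in \cite{JX}. For arbitrary $G$ two results are closest to ours. An amenable invariant subalgebra is supported on the amenable radical \cite{AHO}, and an invariant subfactor $\cM$ satisfies $\cM\subseteq L(N)\subseteq\cM\vee(\cM'\cap L(G))$ for some normal subgroup $N$ \cite[Theorem 3.15]{CD}.

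In this paper we determine the general form of an invariant subalgebra. The relevant group-theoretic object is the \emph{local FC-centre} $\Delta(N)$ of a group $N$. It consists of the elements having finitely many conjugates under each finitely generated subgroup of $N$. It is a characteristic subgroup, it is locally virtually abelian, and it is abelian whenever it is torsion-free. By a \emph{character} we mean a normalised, conjugation invariant, positive definite function.

\begin{definition}\label{def:datum}
A \emph{Plancherel datum} for $G$ consists of a measure preserving action of $G$ on a standard probability space $(Y,\nu)$ and a measurable $G$-equivariant family $(N_y,\tau_y,w_y)_{y\in Y}$ with the following properties.
\begin{itemize}
\item[(i)] $N_y$ is a subgroup of the stabiliser of $y$, and $\tau_y$ is a character of $N_y$ vanishing outside $\Delta(N_y)$. We extend $\tau_y$ to $G$ by zero. We write $\pi_y$ for the associated GNS representation of $N_y$, and also write $\tau_y$ for the trace on $\pi_y(N_y)''$.
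\item[(ii)] For every $f\in L^2(Y,\nu)$ one has $\sum_{g\in G}\big|\int f(y)\tau_y(g)\,d\nu(y)\big|^2=\|f\|_2^2$.
\item[(iii)] $w_y:N_y\to\cU\big(\pi_y(\Delta(N_y))''\big)/\T$ is a homomorphism, and the unitaries $v_y(g)=\pi_y(g)w_y(g)^*$, $g\in N_y$, commute with $w_y(N_y)$.
\end{itemize}
The datum is \emph{reduced} if, for almost every $y$, the algebra $v_y(N_y)''$ is a factor and $N_y$ is generated by $\{g:\tau_y(w_y(g))\neq0\}$.
\end{definition}

Conditions (i) and (ii) give a canonical embedding of $\int^\oplus\pi_y(N_y)''\,d\nu(y)$ into $L(G)$; see Lemma \ref{lem:realise}.

\begin{thmx}\label{thm:A}
For every countable group $G$, the formula
\[\cM=\int_Y^\oplus v_y(N_y)''\,d\nu(y)\]
defines a bijection between isomorphism classes of reduced Plancherel data for $G$ and invariant von Neumann subalgebras of $L(G)$.
\end{thmx}

Decomposing $\cM$ over its centre and splitting the group unitaries in each fibre is a soft argument, in the spirit of Clifford theory and of \cite{CD,CDS}. The content of the theorem is that $\tau_y$ and, above all, $w_y$ live on $\Delta(N_y)$. Thus everything that distinguishes $\cM$ from the algebra of a random subgroup takes place inside a locally virtually abelian group. For locally finite $G$ this is no restriction, and the theorem gives only the soft decomposition. In the absence of torsion it makes the data commutative. Recall that the \emph{Fitting subgroup} $\Fit(G)$ is generated by the nilpotent normal subgroups of $G$.

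\begin{thmx}\label{thm:B}
Suppose that the amenable radical of $G$ is torsion-free.
\begin{itemize}
\item[(i)] Let $\cM\subseteq L(G)$ be invariant, with trace preserving conditional expectation $E$. The operators $g^{-1}E(g)$, $g\in G$, together with the centre of $\cM$, generate an abelian subalgebra of $L(\Fit(G))$.
\item[(ii)] In every Plancherel datum, $A_y=\Delta(N_y)$ is an abelian subgroup of $\Fit(G)$, and $\tau_y$ is the Fourier transform of a probability measure $\mu_y$ on $\widehat{A_y}$. The possible $w_y$ are the homomorphisms $N_y\to\cU(L^\infty(\mu_y)^{N_y})/\T$. The algebra $v_y(N_y)''$ is a factor if and only if, for each $a\in A_y$, the conditional expectation of $\chi\mapsto\chi(a)$ onto $L^\infty(\mu_y)^{N_y}$ is a scalar multiple of $w_y(a)$.
\end{itemize}
\end{thmx}

If in addition $\Fit(G)$ is abelian, then $Y$ is simply a factor of the algebraic action on $\widehat{\Fit(G)}$ and the $\tau_y$ are the Fourier transforms of its conditional measures. Every factor occurs, so this ergodic-theoretic input cannot be removed from a classification. For subfactors it is absent, and the answer is explicit.

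\begin{thmx}\label{thm:C}
Suppose that the amenable radical of $G$ is torsion-free. The invariant subfactors of $L(G)$ are exactly the algebras $\{g\,w(g)^*:g\in N\}''$, where
\begin{itemize}
\item $N$ is a normal subgroup of $G$ whose FC-centre equals its centre $Z(N)$;
\item $w:N\to\cU(L(Z(N)))$ is a homomorphism which is the identity on $Z(N)$ and is $G$-equivariant up to scalars.
\end{itemize}
Such a subfactor is isomorphic to $L(N/Z(N))$.
\end{thmx}

As a by-product, a group with torsion-free amenable radical has the ISR property exactly when it has no non-trivial abelian normal subgroup (Corollary \ref{cor:ISR}). This covers groups with trivial amenable radical, as predicted in \cite{CDS}.

The main step is to locate $w_y$, and we do so in two stages. First we take weak limits along arbitrary sequences of conjugations. The Fourier coefficients of $\cM$ and of its relative commutant turn out to concentrate on finitely many cosets of certain limits of centralisers. This places $w_y$ in the second local FC-centre. The concentration property is a one-sided relative of Popa's intertwining \cite{Popa}. The remaining obstruction is of Heisenberg type. We remove it using characters of nilpotent groups, adapting an argument of Howe \cite{Howe} (see also \cite{LV}).

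\subsection*{Organization of the paper}
Section \ref{sec:prelim} sets up the decomposition over the centre. Sections \ref{sec:conc} and \ref{sec:nil} contain the two stages just described. Theorem \ref{thm:A} is proved in Section \ref{sec:A}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:tf}. Section \ref{sec:ex} gives examples.

\section{Preliminaries on invariant subalgebras and their fibres}\label{sec:prelim}

\subsection*{Notation}
\begin{itemize}
\item We identify $g\in G$ with the corresponding unitary of $L(G)$. The canonical trace is $\tau$, and $\supp x=\{g:\tau(g^{-1}x)\ne0\}$. For $S\subseteq G$, the projection of $\ell^2(G)$ onto $\ell^2(S)$ is $P_S$.
\item Subalgebras are unital. For $\cN\subseteq L(G)$ we write $E_\cN$ for the trace preserving conditional expectation, $(\cN)_1$ for the unit ball, and $\cN^c=\cN'\cap L(G)$. Note that $\cN^{ccc}=\cN^c$ and that $\cN^c$ and $\cN^{cc}$ have the same centre.
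\item We put $g^k=k^{-1}gk$ and $[g,k]=g^{-1}g^k$. The upper central series of $H$ is $Z_j(H)$.
\item $\FC(H)=\FC_1(H)$ is the union of the finite conjugacy classes of $H$, and $\FC_{j+1}(H)$ is the preimage of $\FC(H/\FC_j(H))$.
\item $\Delta_j(H)$ is the set of $g\in H$ such that $g\in\FC_j(\Lambda)$ for every finitely generated $\Lambda\le H$ containing $g$. It suffices to test sufficiently large $\Lambda$. This is a normal subgroup, and $\Delta_1=\Delta$.
\end{itemize}

We use the following facts from \cite[Section 14.5]{Rob}. A finitely generated group with finite conjugacy classes has centre of finite index, and its torsion elements form a finite normal subgroup with free abelian quotient. In particular it is finitely presented and has a characteristic free abelian subgroup of finite index. A finite conjugation invariant set of torsion elements generates a finite group (Dietzmann's lemma).

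Let $\cN$ be invariant. Then $\cN^c$ is invariant and $E_\cN$ commutes with conjugations. Since $E_\cN(g)x=gxg^{-1}E_\cN(g)$ for $x\in\cN$, we have
\begin{equation}\label{eq:basic}
E_\cN(g)^*g\in\cN^c,\qquad E_\cN(g)^*E_\cN(g)\in Z(\cN).
\end{equation}
Let $s_\cN(g)\in Z(\cN)$ be the support projection of $E_\cN(g)^*E_\cN(g)$.

The first lemma is a local form of the usual centraliser argument, for which see \cite[Lemma 4.6]{DJ}.

\begin{lemma}\label{lem:support}
Let $\cZ=L^\infty(Y,\nu)$ be an abelian invariant subalgebra. Let $x\in L(G)$ commute with a finitely generated subgroup $C\le G$. For almost every $y$ fixed by $C$, each $t\in G$ with $E_\cZ(xt^{-1})(y)\neq0$ has finitely many $C$-conjugates.
\end{lemma}

\begin{proof}
If $E_\cZ(xt^{-1})$ is non-zero on a non-null set of fixed points of $C$, then $\tau(fxt^{-1})\ne0$ for some $f\in\cZ$ supported on these fixed points. The element $fx$ commutes with $C$. Its Fourier coefficients are square summable and take one non-zero value on the $C$-conjugates of $t$.
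\end{proof}

Fix now an invariant subalgebra $\cM$, with centre $\cZ=L^\infty(Y,\nu)$. We identify projections of $\cZ$ with subsets of $Y$. For $g\in G$ there is a largest projection $p_g\in\cZ$ commuting with $g$ such that conjugation by $g$ is inner on $\cM p_g$. Moreover, every $t\in\cM(1-p_g)$ with $tx=gxg^{-1}t$ for all $x\in\cM$ is zero \cite{Kal}. Thus $gp_g$ is the product of a unitary of $\cM p_g$ and a unitary of $\cM^cp_g$.

Disintegrate $\cQ=\cM\vee\cM^c$ over $Y$, with fibres $(\cQ_y,\tau_y)$. The fibre $\cM_y$ is a factor commuting with $\cM^c_y$, so
\begin{equation}\label{eq:indep}
\tau_y(xx')=\tau_y(x)\tau_y(x'),\qquad x\in\cM_y,\ x'\in\cM_y^c.
\end{equation}
For almost every $y$, the set $H_y=\{g:y\in p_g\}$ is a subgroup of the stabiliser of $y$, and $\pi_y(g)=(gp_g)(y)$ is a representation of $H_y$. We write
\[\pi_y(g)=v_gw_g,\qquad v_g\in\cU(\cM_y),\quad w_g\in\cU(\cM^c_y).\]
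The factors are unique up to scalars, so $v$ and $w$ are projective representations. Suppressing $y$ from the notation, we put
\[S_v=\{g\in H_y:\tau_y(v_g)\ne0\},\qquad S_w=\{g\in H_y:\tau_y(w_g)\neq0\}.\]
These sets are symmetric and invariant under conjugation by $H_y$.

\begin{proposition}\label{prop:fibre}
The following hold for almost every $y$.
\begin{itemize}
\item[(1)] $\pi_y(H_y)$ spans a dense subspace of $L^2(\cQ_y)$. For $g\in H_y$,
\[E_\cM(g)(y)=\tau_y(w_g)v_g,\quad E_{\cM^c}(g)(y)=\tau_y(v_g)w_g,\quad E_\cZ(g)(y)=\tau_y(\pi_y(g)).\]
The three left-hand sides vanish for $g\notin H_y$.
\item[(2)] $H_y=S_wS_v$.
\item[(3)] $\tau_y\circ\pi_y$ vanishes outside $\Delta(H_y)\cap S_w$.
\item[(4)] If $g\in H_y$ has infinite order, then $1$ is not an eigenvalue of $\pi_y(g)$.
\item[(5)] Let $h\in S_w$ and $a\in H_y$ satisfy $\tau_y(w_h\pi_y(a))\neq0$. Then $a\in S_v$, $ha\in S_w$, and every element of $H_y$ commuting with $h$ has a positive power commuting with $a$.
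\end{itemize}
\end{proposition}

\begin{proof}
For $x'\in\cM^c$, the element $t=E_\cM(x'g)(1-p_g)$ satisfies $tx=gxg^{-1}t$ for $x\in\cM$, so it vanishes. Hence $g(1-p_g)$ is orthogonal to $\cQ$ and $E_\cQ(g)=gp_g$. Together with \eqref{eq:indep} this gives (1).

By (1), for $g\in H_y$ there is $h\in H_y$ with $0\neq\tau_y(\pi_y(h)^*v_g)=\tau_y(v_h^*v_g)\overline{\tau_y(w_h)}$. Then $h\in S_w$ and $h^{-1}g\in S_v$, which proves (2). Statement (3) follows from \eqref{eq:indep} and Lemma \ref{lem:support} with $x=1$. Statement (4) holds because an element of infinite order is a Haar unitary in $L(G)$.

The first two claims of (5) follow from \eqref{eq:indep}. For the last, apply Lemma \ref{lem:support} to $x=h^{-1}E_\cM(h)$ and to the cyclic subgroups commuting with $h$, noting that $x(y)=\tau_y(w_h)w_h^*$.
\end{proof}

Let $D\le H_y$ contain the support of $\tau_y\circ\pi_y$. Then $\pi_y(g)\perp\pi_y(D)$ for $g\notin D$, so by (1)
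\begin{equation}\label{eq:orth}
\pi_y(D)''=\{x\in\cQ_y: x\perp\pi_y(g)\text{ for all }g\in H_y\setminus D\}.
\end{equation}

\section{Concentration of Fourier coefficients on cosets}\label{sec:conc}

Let $K\le G$. Call a set $X\subseteq\ell^2(G)$ \emph{$K$-tight} if for every $\varepsilon>0$ there is a finite $F\subseteq G$ with $\|\xi-P_{FK}\xi\|_2\le\varepsilon$ for all $\xi\in X$. A $K$-tight set is $K'$-tight whenever $K'$ contains a finite index subgroup of $K$. In an invariant subalgebra, tightness spreads from a corner to its central support.

\begin{lemma}\label{lem:central}
Let $\cN$ be invariant and $K\le G$. There is a central projection $q=q(\cN,K)$ of $\cN$ such that
\[\{\zeta\in\cN:(\cN)_1\zeta\text{ is $K$-tight}\}=\cN q.\]
If $a$ lies in the support of an element of $\cN q$, then $KaK$ is a finite union of left cosets of $K$.
\end{lemma}

\begin{proof}
The set on the left is a left ideal, closed in $\cN$ for $\|\cdot\|_2$. Hence it equals $\cN q$ for a projection $q\in\cN$. It is invariant under conjugation by $K$, so $q$ commutes with $K$. Let $z$ be the central support of $q$ in $\cN$.

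Let $x\in\cN z$ and $a\in\supp x$. Then $E_\cN(a)z\ne0$. Since $E_\cN(a)^*E_\cN(a)$ is central, also $E_\cN(a)q\neq0$. For $k\in K$, the element $E_\cN(kak^{-1})q\in(\cN)_1q$ has Fourier coefficient $\|E_\cN(a)q\|_2^2>0$ at $kak^{-1}$. By tightness, the $K$-conjugates of $a$ lie in finitely many left cosets of $K$. So $KaK$ is a finite union of such cosets.

Consequently, right multiplication by $a$ preserves $K$-tightness. Approximating $x$ in $\|\cdot\|_2$ by finite parts of its Fourier series, we see that $(\cN)_1qx$ is $K$-tight. Thus $q\cN z\subseteq\cN q$, that is, $q\cN(z-q)=0$. This forces $q=z$.
\end{proof}

Fix a free ultrafilter on $\mathbb N$. The words ``for most $n$'' and all limits in this section refer to it. Given a sequence $(k_n)$ in $G$, we write $g_n=k_ngk_n^{-1}$ for each $g\in G$, and define the subgroup
\[K(g)=\{t\in G: g_ntg_n^{-1}\text{ takes the same value for most }n\}.\]
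Equivalently, $t\in K(g)$ if for most $m$ it commutes with $g_m^{-1}g_n$ for most $n$.

\begin{lemma}\label{lem:comm}
Let $\cN$ be invariant and $h\in\supp E_\cN(g)$. For every sequence $(k_n)$, the groups $K(g)$ and $K(h)$ are commensurable, and $K(g^{-1}h)$ contains a finite index subgroup of $K(g)$.
\end{lemma}

\begin{proof}
Put $\psi(s,t)=\tau(E_\cN(s)t^{-1})$. By complete positivity $\psi$ is positive definite on $G\times G$ (compare \cite[Section 2]{AGHJ}). It is invariant under simultaneous conjugation, and $|\psi(s,t)|=|\psi(t,s)|=|\psi(s^{-1},t^{-1})|$. Since $\sum_t|\psi(s,t)|^2\le1$, the centralisers satisfy
\begin{equation}\label{eq:index}
[C_G(s):C_G(s)\cap C_G(t)]\le|\psi(s,t)|^{-2}.
\end{equation}
Let $(\rho,\xi)$ be the GNS representation of $\psi$ and let $\eta$ be the weak limit of $\rho(g_n,h_n)\xi$. Then
\[\lim_m\lim_n\psi(g_m^{-1}g_n,h_m^{-1}h_n)=\|\eta\|^2\ge|\langle\xi,\eta\rangle|^2=|\psi(g,h)|^2>0.\]
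Take $t_0,\dots,t_d\in K(g)$ with $d\ge4|\psi(g,h)|^{-4}$. By \eqref{eq:index}, for most $m$ and then for most $n$, some $t_i^{-1}t_j$ with $i\neq j$ commutes with $h_m^{-1}h_n$. There are finitely many pairs $(i,j)$, so one pair works for most $m$ and most $n$. For that pair $t_i^{-1}t_j\in K(h)$. Thus $K(g)\cap K(h)$ has finite index in $K(g)$, and by symmetry in $K(h)$.

Likewise $K(g^{-1})$ and $K(h^{-1})$ are commensurable. The map $t\mapsto\lim h_nth_n^{-1}$ is an isomorphism $K(h)\to K(h^{-1})$. The preimage of $K(g^{-1})\cap K(h^{-1})$ has finite index in $K(h)$ and lies in $K(g^{-1}h)$.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $\cN$ be invariant and let $r\in Z(\cN^c)$ be a projection. Suppose that every $k_n$ commutes with $Z(\cN^c)r$. Then $q(\cN^c,K(g))\ge s_\cN(g)r$ for all $g\in G$.
\end{lemma}

\begin{proof}
Write $\cR=\cN^c$, $E'=E_{\cR^c}$ and $q=q(\cR,K(g))$. Fix $h\in\supp E_\cN(g)$. By \eqref{eq:basic} the contractions $\zeta_n=E'(h_n)^*h_n$ belong to $\cR$. Let $\zeta\in\cR$ be their weak limit. We claim that $(\cR)_1\zeta$ is $K(h)$-tight.

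Approximate $E'(h)^*$ within $\varepsilon$ in $\|\cdot\|_2$ by a finite sum $\sum_{f\in F}\lambda_ff$, where $F\subseteq G$. For $x\in(\cR)_1$ we have $x\zeta_n=E'(h_n)^*xh_n$. Hence $x\zeta$ is within $\varepsilon$ of $\sum_f\lambda_f\lim_nf_nxh_n$, the limits being weak. The coefficient of $\lim_nf_nxh_n$ at $t$ can be non-zero only if $f_n^{-1}th_n^{-1}$ takes the same value for most $n$. If $t$ and $t'$ both have this property, then $t^{-1}t'\in K(h)$. So this limit is supported on a single left coset of $K(h)$, which does not depend on $x$. This proves the claim.

By Lemma \ref{lem:comm}, it follows that $\zeta(1-q)=0$. Put $c=E'(h)^*E'(h)\in Z(\cR)$. Then $E'(\zeta_n)r=k_nck_n^{-1}r=cr$, so $cr(1-q)=E'(\zeta(1-q))r=0$. Thus $E'(h)r(1-q)=0$ for every $h\in\supp E_\cN(g)$. Finally, $E'$ fixes $E_\cN(g)$. Applying $E'$ to the Fourier series of $E_\cN(g)$ gives $E_\cN(g)r(1-q)=0$.
\end{proof}

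We return to the algebra $\cM$ and its fibres.

\begin{proposition}\label{prop:second}
For almost every $y$ one has $\langle S_v\rangle\cap\langle S_w\rangle\subseteq\Delta_2(H_y)$.
\end{proposition}

\begin{proof}
We show that $w_h\in\pi_y(\Delta_2(H_y))''$ for $h\in S_w$. Only countably many conditions on $y$ appear below. After discarding a null set, we may therefore assume that any finitely many of them which hold at $y$ hold together on a set of positive measure.

Put $x=h^{-1}E_\cM(h)$, so that $x(y)=\tau_y(w_h)w_h^*$. Let $t\in H_y$ satisfy $\tau_y(x(y)\pi_y(t)^*)\ne0$. By \eqref{eq:orth} we need to prove that $t\in\Delta_2(H_y)$. Note that $t\in S_v$, by \eqref{eq:indep}. Expanding $x$ in $E_\cZ(xt^{-1})$, we find $a\in\supp x$ with $E_\cZ(at^{-1})(y)\neq0$. By Proposition \ref{prop:fibre}, the element $\delta=at^{-1}$ lies in $\Delta(H_y)$.

Let $\Lambda\le H_y$ be a finitely generated subgroup containing $t$ and $\delta$. There is a non-zero projection $r\in\cZ$ with
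\[r\le s_\cM(h),\qquad r\le s_{\cM^c}(t),\qquad r\le p_k\quad(k\in\Lambda).\]
For $k\in\Lambda$ we can write $kr=x_kx_k'$ with $x_k\in\cU(\cM r)$ and $x'_k\in\cU(\cM^cr)$. In particular $\Lambda$ commutes with $Z(\cM^c)r=Z(\cM^{cc})r$.

Let $(k_n)$ be any sequence in $\Lambda$, and put $K=K(t)$. The sequence $(\delta_n)$ takes finitely many values, so $K=K(a)$. Since $ha\in\supp E_\cM(h)$, Lemma \ref{lem:comm} shows that $K$ contains a finite index subgroup of $K(h)$. Apply Lemma \ref{lem:tight} to the pairs $(\cM^c,t)$ and $(\cM,h)$. We obtain
\[r\le q(\cM^{cc},K),\qquad r\le q(\cM^c,K).\]

Let $\varepsilon=\tau(r)/3$. Choose a finite set $F$ with $\|x_k-P_{FK}x_k\|_2\le\varepsilon$ for all $k\in\Lambda$. The operator norm of $P_{FK}x_k$ is at most $|F|$. Next choose a finite set $F'$ with $\|x'_k-P_{F'K}x'_k\|_2\le\varepsilon/|F|$ for all $k\in\Lambda$. We may take $F'$ inside the union of the supports of the $x'_k$. Then $FKF'K$ is a finite union of left cosets of $K$, by Lemma \ref{lem:central}. The element $kr$ is within $2\varepsilon$ of $(P_{FK}x_k)(P_{F'K}x'_k)$, and its coefficient at $k$ is $3\varepsilon$. Hence $\Lambda\subseteq FKF'K$, and $\Lambda\cap K$ has finite index in $\Lambda$.

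If $t\notin\FC_2(\Lambda)$, we can choose $(k_n)$ so that the $t_n$ are pairwise distinct modulo $\FC(\Lambda)$. But $\Lambda\cap K$ is finitely generated, so it is centralised by $t_m^{-1}t_n$ for some $m\neq n$. Then $t_m^{-1}t_n\in\FC(\Lambda)$, a contradiction. Thus $t\in\Delta_2(H_y)$.

Interchanging $E_\cM$ and $E_{\cM^c}$, the same argument gives $v_h\in\pi_y(\Delta_2(H_y))''$ for $h\in S_v$. So if $g\in\langle S_v\rangle\cap\langle S_w\rangle$, then $\pi_y(g)=v_gw_g$ belongs to $\pi_y(\Delta_2(H_y))''$. By \eqref{eq:orth}, $g\in\Delta_2(H_y)$.
\end{proof}

\section{From the FC-hypercentre to the FC-centre}\label{sec:nil}

This section concerns abstract groups. All representations are unitary and take values in von Neumann algebras with a faithful normal tracial state, denoted by $\tau$.

\begin{lemma}\label{lem:howe}
Let $\Gamma_0$ be a normal subgroup of $\Gamma_1=\langle\Gamma_0,b\rangle$. Let $W\le Z_j(\Gamma_0)$ be finitely generated and normal in $\Gamma_1$. Let $w$ be a representation of $\Gamma_1$ with $\tau(w_b)\neq0$. Then there is a subgroup $J\le W$, normal in $\Gamma_1$, such that
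\begin{itemize}
\item $w(J)$ has a non-zero fixed vector;
\item if $N\le\Gamma_0$ and $[b,N]\subseteq W$, then $b$ has finitely many $N$-conjugates modulo $J$.
\end{itemize}
\end{lemma}

\begin{proof}
For $J\le W$ normal in $\Gamma_0$, let $e_J$ be the projection onto the $w(J)$-fixed vectors. It is central in $w(\Gamma_0)''$, and $e_Je_{J'}=e_{JJ'}$. The group $W$ is finitely generated and nilpotent, so its subgroups satisfy the ascending chain condition. Choose $J$ maximal subject to $\tau(w_be_J)\neq0$. We have
\[\tau(w_be_J)=\tau(e_Jw_be_J)=\tau(w_be_{J^bJ}),\]
so $J^b\subseteq J$. The chain condition gives $J^b=J$. We denote images in $\Gamma_1/J$ by bars.

Put $C=\bar W\cap Z(\bar\Gamma_0)$ and $D=\bar W\cap\FC(\bar\Gamma_0)$. The group $D$ has a characteristic free abelian subgroup of finite index. On this subgroup $\bar\Gamma_0$ acts by a finite group of unipotent matrices, hence trivially. So $[D:C]<\infty$.

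For $\delta\in C\setminus\{e\}$ let $J_\delta\supsetneq J$ be the preimage of $\langle\delta\rangle$, and set $p=e_J\prod_\delta(1-e_{J_\delta})$. This projection commutes with $w(\Gamma_1)$. Expanding the finite partial products and using the maximality of $J$, we get $\tau(w_bp)=\tau(w_be_J)\ne0$. The function $\chi(g)=\tau(w_gp)$ is positive definite and conjugation invariant on $\bar\Gamma_1$. By the mean ergodic theorem,
\begin{equation}\label{eq:mean}
\lim_{m\to\infty}\frac1m\sum_{l=1}^m\chi(g\delta^l)=0,\qquad g\in\bar\Gamma_1,\ \delta\in C\setminus\{e\}.
\end{equation}

Since $\chi(\bar b)\neq0$, it suffices to prove the following by induction on $i$. If $g\in\bar\Gamma_1$ has infinitely many conjugates under a subgroup $N\le\bar\Gamma_0$, and $[g,N]\subseteq\bar W\cap Z_i(\bar\Gamma_0)$, then $\chi(g)=0$. For $i=0$ this is vacuous. For $i\geq1$ there are two cases.

\smallskip\noindent
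{\bf a)} There are $N$-conjugates $g_1,g_2,\dots$ of $g$ in distinct cosets of $D$. For $l\ne m$, the element $g_l^{-1}g_m$ lies in $\bar W\cap Z_i(\bar\Gamma_0)$ and has infinitely many $\bar\Gamma_0$-conjugates. By induction $\chi(g_l^{-1}g_m)=0$. The vectors $w_{g_l}p$ are therefore orthogonal. They all have trace $\chi(g)$, so $\chi(g)=0$.

\smallskip\noindent
{\bf b)} Otherwise two distinct $N$-conjugates of $g$ lie in one coset of $C$. Then $g^n=g\delta$ for some $n\in N$ and $\delta\in C\setminus\{e\}$. Every $g\delta^l$ is conjugate to $g$, and \eqref{eq:mean} gives $\chi(g)=0$.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $\Gamma$ be generated by two finite sets $A$ and $B$, with normal closures $N_A$ and $N_B$. Let $v,w$ be representations of $\Gamma$ such that $\tau\circ v$ has no zero on $A$ and $\tau\circ w$ has no zero on $B$. Let $a\in A\cap N_B$ and $h\in B$. Assume that
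\begin{itemize}
\item[(1)] $N_A\cap N_B\subseteq\FC_j(\Gamma)$ for some $j$;
\item[(2)] if $v_c$ and $w_c$ both have eigenvalue $1$, then $c$ has finite order;
\item[(3)] every element commuting with $h$ has a positive power commuting with $a$ modulo $Z(\Gamma)$.
\end{itemize}
Then $a\in\FC(\Gamma)$.
\end{proposition}

\begin{proof}
Let $U$ be the normal closure of $a$ and the commutators $[a',b]$ with $a'\in A$, $b\in B$. Then $[N_A,N_B]\subseteq U\subseteq N_A\cap N_B$. Also $N_A=\langle A\rangle U$ and $N_B=\langle B\rangle U$.

\smallskip\noindent
{\bf Step 1.} \emph{The group $U$ is finitely generated, and $U\cap\Gamma_0\subseteq Z_j(\Gamma_0)$ for some normal subgroup $\Gamma_0$ of finite index in $\Gamma$.}

Put $U_i=U\cap\FC_i(\Gamma)$, so that $U_j=U$ and $U_0=\{e\}$. Suppose that $U_i$ is the normal closure of a finite set $X$. Then $U_i/U_{i-1}$ is generated by finitely many finite $\Gamma$-conjugacy classes. So it is finitely presented and is centralised by a finite index subgroup of $\Gamma$. Enlarge $X$ so that it generates this quotient. Then $U_{i-1}$ is the normal closure of a finite set: take the relators of $U_i/U_{i-1}$ on $X$, and the relations which express, modulo $U_{i-1}$, the conjugates of elements of $X$ by elements of $(A\cup B)^{\pm1}$ as words in $X$. By descending induction this applies to all $i$. Let $\Gamma_0$ be the intersection of the centralisers of the quotients $U_i/U_{i-1}$.

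\smallskip\noindent
{\bf Step 2.} \emph{The group $U\cap\FC(\Gamma)$ has finite index in $U$.}

The group $W=U\cap\Gamma_0$ is finitely generated and nilpotent. Its torsion subgroup $T$ is finite and normal in $\Gamma$. For $g\in\Gamma$, let $L_g$ be generated by the $\Gamma_0$-conjugates of $g$.

For each $b\in B$, Lemma \ref{lem:howe} with $N=N_A\cap\Gamma_0$ gives a subgroup $J_b$ modulo which $b$ commutes with a finite index subgroup of $N_A$. As $N_A$ is finitely generated, we can choose one finite index subgroup $N_A'\le N_A\cap\Gamma_0$, normal in $\Gamma$, which works for all $b\in B$. Then $[L_b,N'_A]\subseteq J_b$. So for every $\Gamma$-conjugate $b'$ of an element of $B$, and every $c\in[L_{b'},N_A']$, the unitary $w_c$ has eigenvalue $1$. In the same way we find $N_B'$ such that $v_c$ has eigenvalue $1$ for $c\in[L_{a'},N'_B]$, where $a'$ is any conjugate of an element of $A$.

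By (2), the commutator of an element of $L_{a'}\cap N_A'$ and an element of $L_{b'}\cap N_B'$ has finite order. It lies in $W$, hence in $T$. Let $R_A$ be generated by all the $L_{a'}\cap N'_A$, and $R_B$ by all the $L_{b'}\cap N'_B$. These are normal subgroups of $\Gamma$ with $[R_A,R_B]\subseteq T$.

There are finitely many groups $L_{a'}$. They generate $N_A$, are permuted by conjugation, and have finite images in $N_A/R_A$. By Dietzmann's lemma $N_A/R_A$ is finite. So is $N_B/R_B$. Thus $R_AR_B$ has finite index in $\Gamma$, and it centralises $R_A\cap R_B$ modulo $T$. Therefore $R_A\cap R_B\subseteq\FC(\Gamma)$, and this subgroup has finite index in $N_A\cap N_B$.

\smallskip\noindent
{\bf Step 3.} \emph{Conclusion.}

By Step 2 there is a free abelian subgroup $V$ of finite index in $U$, normal in $\Gamma$, on which $\Gamma$ acts through a finite group. Write $V$ additively. If $c\in V$ is fixed by $h$, then (3) gives $(a-1)^2c=0$. Hence $(a-1)c=0$, since $a$ acts with finite order. Taking orthogonal complements of the fixed spaces for an invariant inner product, we get
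\[(a-1)(V\otimes\mathbb Q)\subseteq(h-1)(V\otimes\mathbb Q).\]

Let $\delta=[a,c]$ with $c\in V$. All the elements $a\delta^l$ are conjugate to $a$, so $\tau(v_av_\delta^l)=\tau(v_a)\neq0$. Averaging over $l$ shows that $v_\delta$ has eigenvalue $1$. Similarly, $w_\delta$ has eigenvalue $1$ for $\delta\in(h-1)V$. By (2), $(a-1)V\cap(h-1)V=0$. Together with the inclusion above, this gives $(a-1)V=0$.

So $a$ belongs to $C_U(V)$, a finitely generated normal subgroup of $\Gamma$ in which $V$ is central and of finite index. Modulo its finite torsion subgroup, $C_U(V)$ is a lattice in $V\otimes\mathbb Q$. Since $\Gamma$ acts on this space through a finite group, $a$ has finitely many conjugates.
\end{proof}

\section{Invariant subalgebras for an arbitrary countable group}\label{sec:A}

We keep the notation of Section \ref{sec:prelim}. The following is the rigidity statement behind Theorem \ref{thm:A}.

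\begin{theorem}\label{thm:rigid}
Let $\cM\subseteq L(G)$ be invariant and put $N_y=\langle S_w\rangle$. For almost every $y$, the character $\tau_y\circ\pi_y$ vanishes outside $\Delta(N_y)$, and $w_g\in\pi_y(\Delta(N_y))''$ for every $g\in N_y$.
\end{theorem}

\begin{proof}
We have $\Delta(H_y)\cap N_y\subseteq\Delta(N_y)$, so the first statement follows from Proposition \ref{prop:fibre}(3). For the second, let $h\in S_w$ and $a\in H_y$ satisfy $\tau_y(w_h\pi_y(a))\neq0$. By Proposition \ref{prop:fibre}(5), $a\in S_v$ and $ha\in S_w$, so $a\in N_y$. By \eqref{eq:orth} it suffices to show that $a\in\Delta(H_y)$.

By Proposition \ref{prop:fibre}(2), any finitely generated subgroup of $H_y$ lies in a group $\Lambda$ generated by finite sets $A_0\subseteq S_v$ and $B_0\subseteq S_w$, with $a\in A_0$ and $h,ha\in B_0$. Consider the central extension of $H_y$ by $\T$ given by
\[\widetilde H=\{(g,x,x')\in H_y\times\cU(\cM_y)\times\cU(\cM_y^c):\pi_y(g)=xx'\}.\]
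Its second and third coordinates are genuine representations, which we again call $v$ and $w$. Choose lifts $\tilde a,\tilde h$ of $a,h$. Choose finite sets $A\ni\tilde a$ and $B\ni\tilde h,\tilde h\tilde a$ which project onto $A_0$ and $B_0$, and put $\Gamma=\langle A\cup B\rangle$. Then $\tilde a\in A\cap N_B$. We check the assumptions of Proposition \ref{prop:descent}.

By Proposition \ref{prop:second}, the image of $N_A\cap N_B$ lies in $\FC_2(\Lambda)$. The kernel of $\Gamma\to\Lambda$ is central, so (1) holds with $j=3$.

Suppose that $v_c$ and $w_c$ both have eigenvalue $1$. By \eqref{eq:indep}, so does $v_cw_c$. By Proposition \ref{prop:fibre}(4), some positive power $c^m$ lies in $\T$. Then $v_c^m$ is a scalar with eigenvalue $1$, so $c^m=e$. This proves (2).

Finally, (3) follows from Proposition \ref{prop:fibre}(5). We conclude that $\tilde a\in\FC(\Gamma)$, and hence $a\in\FC(\Lambda)$.
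\end{proof}

We now explain how a datum gives a subalgebra of $L(G)$.

\begin{lemma}\label{lem:realise}
Given a Plancherel datum, there is a unique equivariant embedding $L^\infty(Y,\nu)\subseteq L(G)$ with $\tau(fg)=\int f(y)\tau_y(g)\,d\nu(y)$. Let $n_g$ be the indicator function of $\{y:g\in N_y\}$. The algebra $\cP$ generated by $L^\infty(Y,\nu)$ and the elements $gn_g$ is $\int^\oplus\pi_y(N_y)''\,d\nu(y)$, and $E_\cP(g)=gn_g$.
\end{lemma}

\begin{proof}
Define a functional on the algebraic crossed product $L^\infty(Y,\nu)\rtimes G$ by the formula $\tilde\tau(fg)=\int f(y)\tau_y(g)\,d\nu(y)$. Each $\tau_y$ is positive definite and supported on the stabiliser of $y$, so $\tilde\tau$ is positive and $L^\infty(Y,\nu)$-central. By equivariance it is a trace. Condition (ii) with $f=1$ shows that $\tilde\tau(g)=0$ for $g\neq e$. So the GNS von Neumann algebra of $\tilde\tau$ contains $L(G)$ and $L^\infty(Y,\nu)$. Condition (ii) says that the orthogonal projection onto $\ell^2(G)$ preserves the norm of each $f\in L^\infty(Y,\nu)$. Hence $f\in L(G)$. The embedding is unique because its Fourier coefficients are prescribed.

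The algebra $L^\infty(Y,\nu)$ is central in $\cP$. The fibre of $\cP$ at $y$ is generated by a representation of $N_y$ with trace $\tau_y$, so it is $\pi_y(N_y)''$. Finally, $g(1-n_g)\perp\cP$, because $\tau_y$ vanishes outside $N_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Given a datum, $\cM=\int^\oplus v_y(N_y)''\,d\nu(y)$ is a subalgebra of $\cP$, and it is invariant by equivariance. Suppose the datum is reduced. Then $L^\infty(Y,\nu)$ is the centre of $\cM$, and Lemma \ref{lem:realise} gives
\begin{equation}\label{eq:E}
E_\cM(g)(y)=\begin{cases}\tau_y(w_y(g))\,v_y(g),&g\in N_y,\\0,&g\notin N_y.\end{cases}
\end{equation}
So $\cM$ determines the $G$-space $Y$, the characters $\tau_y(g)=E_{Z(\cM)}(g)(y)$, and the groups $N_y=\langle g:E_\cM(g)(y)\neq0\rangle$. It also determines $v_y(g)$ up to a scalar, as the unitary of the factor $\cM_y$ implementing conjugation by $\pi_y(g)$. Hence it determines $w_y$. This proves injectivity.

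Conversely, let $\cM$ be invariant. Take $Y$ as in Section \ref{sec:prelim} and $N_y=\langle S_w\rangle$, and restrict $\tau_y\circ\pi_y$ and $w$ to $N_y$. This family is measurable and equivariant. Conditions (i) and (iii) hold by Theorem \ref{thm:rigid}, and (ii) is Parseval's identity in $\ell^2(G)$. The embedding of Lemma \ref{lem:realise} is the inclusion $\cZ\subseteq L(G)$. The elements $E_\cM(g)$ generate $\cM$, so $\cM_y=v(N_y)''$ by Proposition \ref{prop:fibre}(1). Thus the datum is reduced and yields $\cM$.
\end{proof}

\section{Groups with torsion-free amenable radical}\label{sec:tf}

An \emph{invariant random subgroup} (IRS) is a random subgroup whose law is invariant under conjugation. By \cite{BDL}, an almost surely amenable IRS is almost surely contained in the amenable radical. To reach the Fitting subgroup we need a random version of Fitting's theorem on products of abelian normal subgroups.

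\begin{proposition}\label{prop:fitting}
Let $A$ be an abelian IRS of a countable torsion-free group $R$, and let $\varepsilon>0$. The set $\{a\in R:\Prob(a\in A)\ge\varepsilon\}$ generates a nilpotent group of class at most $1/\varepsilon$.
\end{proposition}

\begin{proof}
Let $S$ be the set of elements of $R$ which belong with positive probability to some abelian IRS of $R$. It is invariant under conjugation.

\smallskip\noindent
{\bf a)} \emph{If $b\in S$ and $m\ge1$, then $C_R(b^m)=C_R(b)$.} The conjugates of $b$ under $C=C_R(b^m)$ have the same $m$-th power. As $R$ is torsion-free, two of them which commute are equal. So the events that they belong to a given abelian IRS are disjoint. For a suitable IRS these events have the same positive probability, so $b\in\FC(C)$. This group is torsion-free, hence abelian. Thus all $C$-conjugates of $b$ coincide.

\smallskip\noindent
{\bf b)} \emph{If $a,b\in S$, then $[a,b]$ commutes with $a$ and $b$.} By Poincar\'e recurrence, there is $n\geq1$ such that $a$ and $a^{b^n}$ lie together in an abelian IRS with positive probability. So $d=[a,b^n]$ lies in $S$ and commutes with $a$. Similarly, $b$ commutes with $b^{a^m}$ for some $m\ge1$. Then $d^m=[a^m,b^n]=(b^{-n})^{a^m}b^n$ commutes with $b$, and by a) so does $d$. Hence $(b^a)^n=b^nd^{-1}$ commutes with $b$, and by a) so does $b^a$. Thus $[a,b]$ commutes with $b$, and by symmetry with $a$.

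\smallskip
For an abelian IRS $B$, let $I_B(g)$ be the event that $B$ contains a positive power of $g$. For $a,b\in S$ we have $(a^j)^{b^n}=a^j[a,b]^{jn}$ by b). Recurrence therefore gives, up to null sets,
\begin{equation}\label{eq:events}
I_B(a)\cup I_B(b)\subseteq I_B([a,b]).
\end{equation}

\smallskip\noindent
{\bf c)} \emph{If $a,b\in S$, then $[a,b]\in S$.} Take independent abelian IRSs $B$ and $B'$ containing $a$ and $b$, respectively, with positive probability. If $a\in B$, then by \eqref{eq:events} the group $B$ contains a positive power of $a^b=a[a,b]$. By a), $a^b$ centralises $B$, and hence so does $[a,b]$. The same applies to $B'$. So with positive probability $[a,b]$ lies in the centre of $\langle B,B'\rangle$, which is an abelian IRS.

\smallskip
Let $a,b\in S$ with $[a,b]\neq e$. No positive powers of $a$ and $b$ commute, so $I_A(a)$ and $I_A(b)$ are disjoint. By \eqref{eq:events},
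\[\Prob(I_A([a,b]))\ge\Prob(I_A(a))+\Prob(I_A(b)).\]
By c) we can iterate this. A non-trivial left-normed commutator $c$ of length $n$ in the given generators thus satisfies $n\varepsilon\le\Prob(I_A(c))\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $R$ be the amenable radical of $G$, and consider a Plancherel datum. The groups $A_y=\Delta(N_y)$ form an amenable IRS of $G$. So $A_y\subseteq R$ almost surely, and $A_y$ is torsion-free, hence abelian. If $a\in A_y$ with positive probability, then all $G$-conjugates of $a$ lie in $A_y$ with the same probability. By Proposition \ref{prop:fitting} they generate a nilpotent group. Thus $A_y\subseteq\Fit(G)$ almost surely.

The algebra $\mathcal A=\int^\oplus\pi_y(A_y)''\,d\nu(y)$ is abelian. It is the closed span of the elements $fa$ with $f$ supported on $\{y:a\in A_y\}$. The Fourier coefficient of such an element at $g$ is $\int f(y)\tau_y(ag^{-1})\,d\nu(y)$, which vanishes for $g\notin\Fit(G)$. So $\mathcal A\subseteq L(\Fit(G))$. For the reduced datum of $\cM$, formula \eqref{eq:E} shows that $g^{-1}E_\cM(g)\in\mathcal A$. This proves (i).

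By Bochner's theorem $\pi_y(A_y)''=L^\infty(\widehat{A_y},\mu_y)$ for a probability measure $\mu_y$. Since the unitaries $w_y(g)$ commute with each other, condition (iii) of Definition \ref{def:datum} says that they lie in $\mathcal I_y=L^\infty(\mu_y)^{N_y}$.

We check that $\mathcal I_y$ is the whole centre of $\pi_y(N_y)''$. Let $x$ be central in $\cP$ and let $C\le G$ be finitely generated. Then $x1_{\{y:\,C\subseteq N_y\}}$ commutes with $C$. By Lemma \ref{lem:support}, $x(y)\perp\pi_y(t)$ for $t\in N_y\setminus A_y$, so $x(y)\in\mathcal I_y$.

Now $v_y(N_y)$ and $\mathcal I_y$ generate $\pi_y(N_y)''$, so the centre of $v_y(N_y)''$ lies in $\mathcal I_y$. Hence $v_y(N_y)''$ is a factor if and only if $E_{\mathcal I_y}(v_y(g))=E_{\mathcal I_y}(\pi_y(g))w_y(g)^*$ is a scalar for all $g\in N_y$. For $g\notin A_y$ this element is zero. This completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
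Let $\cM$ be an invariant subfactor. In its reduced datum $Y$ is a point, $N$ is normal and the character is the regular one. By Theorem \ref{thm:B}, $\cM=\{gw(g)^*:g\in N\}''$ for an equivariant homomorphism $w:N\to\cU(Z(L(N)))/\T$.

Taking commutators of the generators, we get $[N,N]\subseteq\cM$. The sum over a finite conjugacy class of $N$ contained in $[N,N]$ is central in $\cM$, hence scalar. So $\FC(N)\cap[N,N]=\{e\}$. It follows that $\FC(N)=Z(N)$ and $Z(L(N))=L(Z(N))$.

As $\T$ is divisible, $w$ lifts to a homomorphism into the abelian group $\cU(L(Z(N)))$. For $c\in Z(N)$, the element $cw(c)^*$ is central in $\cM$, hence a scalar. The resulting homomorphism $Z(N)\to\T$ extends to $N$, since $Z(N)$ embeds in $N/[N,N]$. Multiplying $w$ by this extension, we arrange that $w(c)=c$.

Conversely, let $(N,w)$ be as in the statement. Then $g\mapsto gw(g)^*$ is a representation of $N/Z(N)$, and $gw(g)^*\perp L(Z(N))$ for $g\notin Z(N)$. So it generates an invariant subalgebra $\cM\cong L(N/Z(N))$ with $\cM\cap L(Z(N))=\C1$. Since $\cM$ and $L(Z(N))$ generate $L(N)$, the centre of $\cM$ lies in $Z(L(N))=L(Z(N))$. Hence it is trivial.
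\end{proof}

\begin{corollary}\label{cor:ISR}
A countable group with torsion-free amenable radical has the ISR property if and only if it has no non-trivial abelian normal subgroup.
\end{corollary}

\begin{proof}
If there is no such subgroup, then $\Fit(G)=\{e\}$. By Theorem \ref{thm:B}, $E_\cM(g)\in\C g$ for every invariant $\cM$ and every $g$, so $\cM$ is generated by group elements. Conversely, let $A\ne\{e\}$ be an abelian normal subgroup. It is torsion-free, so the fixed points of the inversion in $L(A)$ form an invariant subalgebra which does not come from a subgroup, as in \cite[Example 3.5]{AJ}.
\end{proof}

\section{Examples}\label{sec:ex}

We end with examples which show the role of the different parts of the statements.

\begin{example}
Let $G=GL(\infty,F_2)\ltimes F_2^\infty$, and let $Y$ be the dual of $F_2^\infty$ with Haar measure. Let $N_y$ be the stabiliser of $y$, let $\tau_y$ be $y$ extended by zero, and let $w_y$ be trivial. The resulting algebra is the unique exotic subalgebra of \cite{ADJS}, since the projection $f_g$ used there is the indicator function of the fixed point set of $g$. Every non-zero vector has infinitely many $N_y$-conjugates. So $\Delta(N_y)$ cannot be replaced by $\FC(N_y)$ in Definition \ref{def:datum}.
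\end{example}

\begin{example}
Let $G=\Z\times F$ with $F$ a non-abelian free group. Let $Y$ be any measurable quotient of $\widehat\Z$, with conditional measures $\mu_y$. Choose measurably normal subgroups $F_y\trianglelefteq F$ and homomorphisms $w_y:\Z\times F_y\to\cU(L^\infty(\mu_y))$. Every such choice gives a Plancherel datum with $N_y=\Z\times F_y$. If $\cM$ is the associated algebra, then $\cM^{\otimes\Z}$ is an invariant subalgebra of $L(G\wr\Z)$. So random subgroups and non-trivial twists occur already for torsion-free ICC groups.
\end{example}

\begin{example}
Let $H=\langle a,b\rangle$ be the integer Heisenberg group, with $z=[a,b]$, and let $G=\Z\times H$. For a projection $p\neq0,1$ in $L(\Z)$, the algebra $pL(\langle a,z\rangle)+(1-p)L(\langle b,z\rangle)$ is abelian and invariant. Its support contains $a$ and $b$. So $\Fit(G)$ cannot be replaced by an abelian subgroup in Theorem \ref{thm:B}(i).
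\end{example}

\begin{example}
Let $\cM$ be the centre of $L(A_5)$. In an irreducible representation $\pi$ with normalised character $\chi$, the operator $g^{-1}E_\cM(g)$ acts as $\chi(g)\pi(g)^{-1}$. For non-trivial $\pi$, the elements with $\chi(g)\neq0$ generate $A_5$, so these operators do not all commute. Thus Theorem \ref{thm:B} fails without an assumption on torsion.
\end{example}

\end{document}
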